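# Reasonable bounds in the polynomial Szemerédi theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $\{1,\dots,N\}$ containing no nontrivial progression $x,x+P_2(y),\dots,x+P_k(y)$ has size $O(N\exp(-(\log\log\log\log N)^c))$. This holds for every family of distinct integer polynomials with zero constant term, and more generally for every jointly intersective family.

## 1. Introduction

Let $k\ge2$ and let $P_1=0,P_2,\dots,P_k\in\mathbb Z[y]$ be distinct. A *nontrivial progression* is a tuple
$$x+P_1(y),\ \dots,\ x+P_k(y)\qquad(x\in\mathbb Z,\ y\ge1)$$
with distinct entries. The family is *jointly intersective* if for every $q\ge 1$ there is an integer $y$ with $q\mid P_i(y)$ for all $i$. This holds, for example, if all $P_i(0)=0$. If it fails for some $q$, then $q\mathbb Z$ contains no progression.

Bergelson and Leibman [BL] proved that every set of positive upper density contains a nontrivial progression when all $P_i(0)=0$. Bergelson, Leibman and Lesigne [BLL] extended this to jointly intersective families. These proofs give no bounds, and Gowers [G2, Problem 11.4] asked for a quantitative version.

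### Previous results

Density bounds with a bounded number of iterated logarithms were known for the following families.

* **Linear polynomials:** Gowers [G1] and Leng–Sah–Sawhney [LSS2]. Quasipolynomial bounds appear in the recent preprint [O].
* **Two-point patterns:** Sárközy, Lucier [Lu] and many later authors.
* **Multiples of one polynomial:** Prendiville [Pr], Peluse–Sah–Sawhney [PSS], Kravitz–Kuca–Leng [KKL] and Altman–Sawhney [AS]. The last paper obtains $(\log\log\log N)^{-c}$ for multiples of any polynomial with zero constant term. It also treats "transferable" patterns modulo a prime.
* **Distinct degrees and zero constant terms:** Peluse–Prendiville [PP], Peluse [P] and Shao–Wang [SW], with density $(\log N)^{-c}$.
* **The pattern $x,x+y,x+2y,x+y^3$:** Bychawski–Głowacki–Spyrydonov [BGS], with density $\exp(-(\log\log\log N)^c)$. They note that $y^3$ can be replaced by any polynomial of degree at least three with zero constant term.

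The general case remained open. Even $x,x+y,x+2y,x+y^2$ is described in [BGS] as out of reach of degree lowering and of transference.

### New results

**Theorem 1.** *Let $P_1=0,P_2,\dots,P_k\in\mathbb Z[y]$ be distinct and jointly intersective. There is $C=C(P_1,\dots,P_k)$ such that, if $0<\alpha\le1/10$ and*
$$N\ge\exp\exp\exp\exp\big(\log^C(1/\alpha)\big),$$
*then every $A\subset[N]=\{1,\dots,N\}$ with $|A|\ge\alpha N$ contains a nontrivial progression.*

Taking a largest colour class gives the following.

**Corollary 2.** *If $r\ge10$ and $N\ge\exp\exp\exp\exp(\log^Cr)$, then every $r$-colouring of $[N]$ contains a monochromatic nontrivial progression.*

For general families with zero constant terms, the previous colouring bound was Shelah's primitive recursive one [Sh].

Theorem 1 covers every family in $\mathbb Z[y]$ for which the qualitative statement is true. For the special families listed above, stronger bounds are generally known. We do not treat patterns in $\mathbb Z^n$.

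### Method

The framework is an energy increment, phrased in terms of *maximal translates* like the density increment that Chapman and Prendiville [CP] used for Brauer configurations. The variable $y$ cannot be translated freely, but $x$ can. So one chooses a modulus and a length that work for all translates at once, and only then moves to the translate maximising a potential. The potential is almost preserved by any such refinement. Our potential is the energy of $A$ against a nilsequence. Related energy increments across scales appear in [TZ] and [SWi].

For the iteration to close, we need a lower bound for the number of progressions weighted by an equidistributed nilsequence. This bound must be **independent of the dimension and complexity of the nilmanifold**. It is the main new ingredient (Proposition 8). We prove it by replacing $(x,x^2,\dots,x^s)$ with a free vector. This turns the polynomial pattern into a translation- and dilation-invariant *linear* pattern in a fixed lattice $\mathbb Z^m$, and that pattern is controlled by a Gowers norm.

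## 2. Tools

Fix the polynomials and let $d$ be their largest degree. All implied constants, and the constants $c,C>0$, may depend on the polynomials. So may the integer $s\ge k$, which is fixed in Lemma 5. We write $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$.

The $P_i$ have a common root $y_*\in\mathbb C$. Otherwise some $\mathbb Z[y]$-combination of them would be a nonzero integer, contradicting joint intersectivity. In particular, $P_i-P_j$ is nonconstant for $i\ne j$.

### Nilmanifolds

We use the conventions of [GT2]. A *$(D,K)$-nilmanifold*, where $D,K\ge2$, is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group of dimension at most $D$. It carries a filtration $G=G_0=G_1\ge\dots\ge G_{s+1}=\{1\}$ and an adapted $K$-rational Mal'cev basis $(X_l)$. The basis identifies the Lie algebra $\mathfrak g$ with $\mathbb R^{\dim G}$ and defines a metric on $G/\Gamma$.

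A subspace has *height* at most $K$ if it has a basis of rational vectors whose entries have height at most $K$. We write
$$K^*\ \text{ for any quantity at most }K^{D^{O(1)}},\qquad K^+\ \text{ for any quantity at most }K^{\exp(D^{O(1)})}.$$
By Cramer's rule, linear algebra in dimension $D^{O(1)}$ turns data of height $K$ into data of height $K^*$.

A polynomial map $\xi(n)=\sum_\nu n^\nu\xi_\nu$ from $\mathbb R^m$ to $\mathfrak g$ is *adapted* if $\xi_\nu\in\mathfrak g_{|\nu|}$ for all $\nu$. Adapted maps form a Lie algebra under the pointwise bracket and are preserved by real affine substitutions. Their exponentials are exactly the polynomial sequences, and these form a group. A *$(D,K)$-nilsequence* is a function $F(e^{\xi(n)}\Gamma)$ on a $(D,K)$-nilmanifold, with $\xi$ adapted and $\|F\|_{\rm Lip}\le K$.

We use three standard facts. See [GT2, Appendix A], and [Le, Appendix B] for the dependence on $D$.

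* **(N1)** A product of $D^{O(1)}$ $(D,K)$-nilmanifolds is a $(D^{O(1)},K)$-nilmanifold, and its projections are $K^*$-Lipschitz.
* **(N2)** There is a positive integer $r_0\le K^*$ with $e^X\in\Gamma$ for all $X\in r_0\mathbb Z^{\dim G}$.
* **(N3)** If $|X|\le K$, then $z\mapsto e^Xz$ is $K^*$-Lipschitz on $G/\Gamma$ and moves each point by at most $K^*|X|$.

For a rational subalgebra $\mathfrak h\subset\mathfrak g$, let $\mu_{\mathfrak h}$ be the Haar probability measure on $\exp(\mathfrak h)\Gamma/\Gamma$. A *character* of $\mathfrak h$ is a rational linear form on $\mathfrak h$ vanishing on $[\mathfrak h,\mathfrak h]$.

### Quoted theorems

**Theorem A** (Leng–Sah–Sawhney [LSS1, Theorem 1.2]). *Let $0<\delta\le1/10$. There is $B=\exp(\log^{O(1)}(1/\delta))$ with the following property. If $h:[L]\to[-1,1]$ has $\|h\|_{U^{s+1}[L]}\ge\delta$, then $\mathbb E_{[L]}h\psi\ge1/B$ for some $(B,B)$-nilsequence $\psi$ with values in $[-1,1]$.*

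Here we have taken a real or imaginary part and rescaled.

**Theorem B** (Green–Tao [GT2, Theorem 2.9], with the dimension dependence of Tao–Teräväinen [TT, Appendix A]). *Let $G/\Gamma$ be a $(D,K)$-nilmanifold and let $\mathfrak h$ be a subalgebra of height at most $K$. Let $\xi:\mathbb R\to\mathfrak h$ be a polynomial of degree $O(1)$, and let $\|F\|_{\rm Lip}\le K$. Suppose that*
$$\Big|\mathbb E_{n\in[M]}F(e^{\xi(n)}\Gamma)-\int F\,d\mu_{\mathfrak h}\Big|\ge1/K.$$
*Then there is a nonzero character $\chi$ of $\mathfrak h$, of height $K^+$, such that $\chi(\xi(n))=\sum_jc_jn^j$ satisfies $\|c_j\|\le K^+M^{-j}$ for all $j\ge1$.*

To obtain this form, apply the cited theorem on the subnilmanifold, using [GT2, Proposition A.10 and Lemma A.17]. Use the filtration $\mathfrak h\cap\mathfrak g_{\lceil j/b\rceil}$, where $b\ge1$ bounds $\deg\xi$. Multiplying $\chi$ by $b!$ passes from binomial to monomial coefficients.

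**Theorem C** (Leon Green; see [GT2, §1]). *Let $\mathfrak h$ be a rational subalgebra and let $Y\in\mathfrak h$. If $\chi(Y)\notin\mathbb Z$ for every nonzero character $\chi$, then $(e^{nY}\Gamma)_{n\ge1}$ is equidistributed for $\mu_{\mathfrak h}$.*

**Theorem D** (Schmidt; see [LSS2, Proposition 2.2]). *Given reals $\theta_1,\dots,\theta_D$ and integers $j,Q\ge1$, there is $q\in[Q]$ with $\max_l\|q^j\theta_l\|\ll_jDQ^{-c_j/D^2}$.*

### Two elementary lemmas

The first resembles the preservation of maximal translate density in [CP, §3.2].

**Lemma 3.** *Let $h:[L]^m\to[-2,2]$ and $qL'\le L/2$. The average of $\mathbb E_\Omega h$ over all boxes $\Omega=a+q[L']^m$ contained in $[L]^m$ equals $\mathbb E_{[L]^m}h+O_m(qL'/L)$.*

*Proof.* For each fixed $n\in[L']^m$, the point $a+qn$ ranges over a subcube of $[L]^m$ of side at least $L-qL'$. ∎

**Lemma 4.** *Let $f,\varphi$ take values in $[0,1]$ and let $\psi$ take values in $[-1,1]$. Suppose that $\mathbb E(f-\varphi)\psi\ge\tau>0$. Then $\varphi'=\max(0,\min(1,\varphi+\tau\psi))$ satisfies $\mathbb E(f-\varphi')^2\le\mathbb E(f-\varphi)^2-\tau^2$.*

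*Proof.* Use $|f-\varphi'|\le|f-\varphi-\tau\psi|$ and expand the square. ∎

## 3. Control by local Gowers norms

The next lemma is Bergelson's PET induction [B] with short shifts, as in [TZ]. Its important feature is that the lower bounds $\delta^C$ do not depend on the coefficients of the polynomials.

**Lemma 5.** *There are $s\ge k$ and $C$, depending only on $k$ and $d$, with the following property. Let $R_1,\dots,R_k\in\mathbb Z[y]$ have degrees at most $d$, coefficients bounded by $K\ge2$, and nonconstant pairwise differences. Let $0<\delta\le1/10$ and $L\ge M\ge(K/\delta)^C$. Suppose that $f_1,\dots,f_k:\mathbb Z\to[-1,1]$ are supported on $[L]$ and*
$$\Big|\frac1L\sum_{x\in\mathbb Z}\mathbb E_{y\in[M]}\prod_jf_j(x+R_j(y))\Big|\ge\delta.$$
*Then for each $i$ there are positive integers $Q\le(K/\delta)^C$ and $L'\asymp M^{1/2}$ such that*
$$\|f_i(a+Q\,\cdot)\|_{U^{s+1}[L']}\ge\delta^C$$
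*for a proportion at least $\delta^C$ of the translates $a+Q[L']\subset[L]$.*

*Proof.* By symmetry take $i=1$. Call nonconstant integer polynomials $p_1,\dots,p_r$ a *system* if $p_1$ has maximal degree and $p_1-p_j$ is nonconstant for $j\ge2$. We maintain an inequality
$$\Big|\frac1L\sum_xg_0(x)\,\mathbb E_{y\in[M]}\prod_{j=1}^rg_j(x+p_j(y))\Big|\ge\delta'\tag{1}$$
for a system. Here $g_1=f_1$, and each $g_j$ takes values in $[-1,1]$ and is supported on at most $L$ points. To start, shift $x$ by $-R_j(y)$, where $j\ne1$ maximises $\deg(R_1-R_j)$.

Suppose that $\deg p_1\ge2$. Choose a member $p_*$ of least degree. If all degrees are equal, choose it with leading coefficient different from that of $p_1$, if possible. For each $j$, we have
$$\deg\big(p_1(y+h)-p_j(y+h')\big)\ge\deg p_1-1\tag{2}$$
for all but at most one value of $h-h'$.

Put $H=\lceil8r/\delta'^2\rceil$. In (1), replace $y$ by $y+h$ and average over $h\in[H]$. This costs at most $2H/M\le\delta'/2$. By Cauchy–Schwarz,
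$$\mathbb E_{h,h'\in[H]}\ \frac1L\sum_x\mathbb E_y\prod_{j=1}^rg_j(x+p_j(y+h))\,g_j(x+p_j(y+h'))\ge\delta'^2/4.$$
At most a proportion $r/H$ of pairs violate (2) for some $j$. So we can fix $h,h'$ satisfying (2) for all $j$, with inner expression at least $\delta'^2/8$.

Shift $x$ by $-p_*(y+h')$. At least one factor now has a constant shift, and we collect all such factors into a new $g_0$. The remaining polynomials form a system with first member $p_1(y+h)-p_*(y+h')$. Indeed, its differences from the others are nonconstant by (2) and by hypothesis. Its degree is $\deg p_1$ unless all the $p_j$ have the same leading term. In that case its degree is $\deg p_1-1$, which is again maximal.

Let $w_e$ be the number of distinct leading coefficients among the members of degree $e$. The step preserves $w_e$ for $e>\deg p_*$ and lowers it for $e=\deg p_*$. So $(w_d,\dots,w_1)$ decreases lexicographically, while $r$ at most doubles. By induction on this well-ordering, the number of steps is bounded in terms of $k$ and $d$.

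We end with a linear system whose coefficients are at most $(K/\delta)^{O(1)}$. Shifting $x$ by $-p_1(y)$ gives
$$\Big|\frac1L\sum_x\mathbb E_y\,f_1(x)\prod_{j=1}^{s+1}b_j(x+c_jy)\Big|\ge\delta^{O(1)},$$
where $|b_j|\le1$ and the integers $c_j$ satisfy $0<|c_j|\le(K/\delta)^{O(1)}$. We have padded with factors $b_j=1$, $c_j=1$, so that $s\ge k$ depends only on $k$ and $d$.

Put $Q=\prod_j|c_j|$, $L_0=\lfloor M^{1/2}\rfloor$ and $L'=(s+1)L_0$. Substitute
$$(x,y)\mapsto\Big(x+Q\sum_jn_j,\ y-\sum_jQn_j/c_j\Big)$$
and average over $n\in[L_0]^{s+1}$. The error is $O(QL_0/M)$.

The factor $b_j$ is now independent of $n_j$. For fixed $x,y$, embed $[L']$ in $\mathbb Z/2^{s+1}L'\mathbb Z$ and absorb each cutoff $1_{[L_0]}(n_j)$ into a factor with a different index. Then $s+1$ applications of Cauchy–Schwarz bound the average over $n$ by $O(\|f_1(x+Q\,\cdot)\|_{U^{s+1}[L']})$. Hence
$$\frac1L\sum_x\|f_1(x+Q\,\cdot)\|_{U^{s+1}[L']}\ge\delta^{O(1)}.$$
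Only $O(QL')$ translates meet $[L]$ without being contained in it, and every norm is at most $1$. The lemma follows. ∎

## 4. Linear configurations in $\mathbb Z^m$

In this section constants may also depend on $m$, $U$ and $\deg\Delta$. In our application these depend only on the $P_i$.

**Proposition 6.** *Let $U\subset(\mathbb Q^m)^k$ be a subspace containing the diagonal. Suppose that each pair of coordinate projections $(\pi_i,\pi_j):U\to\mathbb Q^m\times\mathbb Q^m$, $i\ne j$, is onto. Let $\Delta$ be a nonzero polynomial on $U$. If $0<\alpha\le1/10$ and $L\ge\exp\exp(\log^C(1/\alpha))$, then for every $S\subset[L]^m$ of density at least $\alpha$ there is $u\in U\cap S^k$ with $\Delta(u)\ne0$.*

The proof follows the Heath-Brown–Szemerédi density increment as developed in [GT1, LSS2]. We first need a several-variable form of [LSS2, Lemma 2.1], which we prove by the same method.

**Lemma 7.** *Let $\psi$ be a $(D,K)$-nilsequence on $\mathbb Z^m$, let $L\ge K^{D^C}$, and let $h:[L]^m\to[-2,2]$. There is a box $\Omega=a+q[L']^m\subset[L]^m$ with $L'\ge L^{1/D^{O(1)}}$ such that $\psi$ varies by at most $1/K$ on $\Omega$ and $\mathbb E_\Omega h\ge\mathbb E_{[L]^m}h-1/K$.*

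*Proof.* Write $\psi=F(e^\xi\Gamma)$. Say that $\xi$ has *type* $(i,j)$ if it takes values in $\mathfrak g_i$ and has degree at most $j$ modulo $\mathfrak g_{i+1}$. Initially it has type $(1,1)$. Type $(i,-1)$ means that $\xi$ takes values in $\mathfrak g_{i+1}$, which implies type $(i+1,i+1)$.

Suppose that $\xi$ has type $(i,j)$ with $0\le j\le i\le s$. Write its degree-$j$ part modulo $\mathfrak g_{i+1}$ as $\sum\theta_{\nu,l}n^\nu X_l$, with $X_l\in\mathfrak g_i$. There are $O(D)$ coefficients.

If $j\ge1$, Theorem D gives $q\le L^{1/2}$ such that
$$q^j\theta_{\nu,l}=z_{\nu,l}+\varepsilon_{\nu,l},\qquad z_{\nu,l}\in\mathbb Z,\quad|\varepsilon_{\nu,l}|\ll DL^{-c/D^2}.$$
Put $L'=\lfloor L^{c/(2sD^2)}\rfloor$ and choose the box $a+q[L']^m\subset[L]^m$ on which $h$ has largest mean. Define
$$\sigma(n)=\sum\varepsilon_{\nu,l}n^\nu X_l,\qquad\gamma(n)=\prod e^{z_{\nu,l}n^\nu X_l},\qquad e^{\xi'(n)}=e^{-\sigma(n)}e^{\xi(a+qn)}\gamma(n)^{-1}.$$
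Then $\xi'$ is adapted. It has type $(i,j-1)$, because $[\mathfrak g_i,\mathfrak g_i]\subset\mathfrak g_{i+1}$. Since $\gamma(n)\in\Gamma$ for integer $n$, (N3) gives
$$\psi(a+qn)=F(e^{\xi'(n)}\Gamma)+O(K^*L^{-c/(2D^2)})\qquad(n\in[L']^m).$$
By Lemma 3, the mean of $h$ drops by at most $O(L^{-1/4})$.

If $j=0$, use the same formulas with $q=1$, $a=0$, $L'=L$ and $|\varepsilon_{\nu,l}|\le1$. Now $\sigma$ is a constant, and we replace $F$ by $F(e^\sigma\,\cdot)$. This has Lipschitz norm $K^*$, and no error arises.

After $O(1)$ steps $\xi$ vanishes. Each error is at most $K^*L^{-1/D^{O(1)}}$ in terms of the original $L$, so their sum is acceptable if $C$ is large. ∎

*Proof of Proposition 6.* Let $U_L=U\cap([L]^m)^k$. Since $U$ contains the diagonal, $|U_L|\asymp L^{\dim U}$. Put
$$T(f_1,\dots,f_k)=\mathbb E_{u\in U_L}\prod_if_i(u_i),\qquad T(f)=T(f,\dots,f).$$
Each fibre of $\pi_i$ contains $O(L^{\dim U-m})$ points of $U_L$. So for a constant $C_0\ge1$,
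$$|T(f_1,\dots,f_k)|\le C_0\,\mathbb E|f_i|\prod_{j\ne i}\|f_j\|_\infty.\tag{3}$$

*Step 1: an inverse theorem for $T$.* Suppose that the $f_j$ take values in $[-1,1]$ and that $|T(f_1,\dots,f_k)|\ge\delta/k$, where $0<\delta\le1/10$. We claim that each $f_i$ has correlation at least $1/B$ with a $[-1,1]$-valued $(B,B)$-nilsequence on $\mathbb Z^m$. Here $B=\exp(\log^{O(1)}(1/\delta))$, and we may take $B\ge1/\delta$.

Fix integer equations defining $U$, and let $U_p$ be their solution space modulo a prime $p\in[CL,2CL]$. For large $C$, the space $U_p$ has dimension $\dim U$, its pair projections are onto, and its points in $([L]^m)^k$ are exactly $U_L$. Extending the $f_j$ by zero, we get $|T|\ll|\mathbb E_{u\in U_p}\prod_jf_j(u_j)|$.

Replace $u$ by $u+\sum_{j\ne i}v_j$, with independent uniform $v_j\in U_p\cap\ker\pi_j$. The $j$th factor does not depend on $v_j$, and $\pi_i(v_j)$ is uniform on $\mathbb F_p^m$. Cauchy–Schwarz gives
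$$|T|\ll\|f_i\|_{U^{k-1}(\mathbb F_p^m)}\le\|f_i\|_{U^{s+1}(\mathbb F_p^m)}.$$
The map $\iota(n)=\sum_ln_l(2L)^{l-1}$ is a Freiman $2$-isomorphism from $[L]^m\subset\mathbb F_p^m$ onto a subset of $[(2L)^m]$. Hence $f_i\circ\iota^{-1}$, extended by zero, has $U^{s+1}[(2L)^m]$-norm $\gg\delta$. Applying Theorem A and composing with $\iota$ proves the claim.

*Step 2: a density increment.* Suppose that $S$ has density $\beta\ge\alpha$, that $\Delta$ vanishes on $U\cap S^k$, and that $L\ge\exp(B^C)$, where
$$c=\frac1{8kC_0},\qquad\delta=(c\alpha)^{k+1}$$
and $B$ is given by Step 1. Let $f=1_S$. The Schwartz–Zippel lemma gives $T(f)=O(1/L)$.

For $\varphi:\mathbb Z^m\to[0,1]$ write $\psi_\varphi=\max(0,\varphi-(1+2c)\beta)$. We construct $\varphi$ with
$$|T(f)-T(\varphi)|\le\delta,\qquad|\mathbb E(f-\varphi)|\le\delta,\qquad|\mathbb E(f-\varphi)\psi_\varphi|\le\delta.\tag{4}$$
Start with $\varphi=\beta$. If the first condition fails, telescoping and Step 1 give a nilsequence having correlation at least $1/B$ with $f-\varphi$. If another condition fails, $\pm1$ or $\pm\psi_\varphi$ has such correlation. In each case apply Lemma 4 with $\tau=1/B$.

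This stops within $B^2$ steps. Each step adds at most one factor to the nilmanifold. On the final product, each step at most doubles the Lipschitz constant and adds $\exp(B^{O(1)})$ to it. So $\varphi$ and $\psi_\varphi$ are $(D,K)$-nilsequences with $D=B^{O(1)}$ and $K=\exp(B^{O(1)})$. We may assume $K\ge10/\delta$.

We claim that $\mathbb E\psi_\varphi\ge c\beta$. Otherwise $\varphi-\psi_\varphi$ takes values in $[0,(1+2c)\beta]$ and has mean at least $(1-2c)\beta$. Comparing it with the constant $(1+2c)\beta$ by (3) gives
$$T(\varphi)\ge T(\varphi-\psi_\varphi)\ge(1-4ckC_0)\big((1+2c)\beta\big)^k\ge\beta^k/2.$$
This contradicts (4) and $T(f)=O(1/L)$.

Therefore $h=(f-(1+c)\beta)\psi_\varphi$ satisfies
$$\mathbb Eh\ge\mathbb E(\varphi-(1+c)\beta)\psi_\varphi-\delta\ge c^2\beta^2-\delta\ge\delta.$$
Apply Lemma 7 to $\psi_\varphi$ and $h$, and let $v\ge0$ be a value of $\psi_\varphi$ on the resulting box $\Omega$. Then
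$$v\,\mathbb E_\Omega(f-(1+c)\beta)\ge\delta-3/K>0.$$
So $S$ has density greater than $(1+c)\beta$ on $\Omega=a+q[L']^m$, where $L'\ge L^{1/B^{O(1)}}$.

*Step 3: iteration.* Rescale $\Omega$ to $[L']^m$. This preserves $U$ and replaces $\Delta$ by another nonzero polynomial of the same degree. Step 2 can be applied only $O(\log(1/\alpha))$ times before the density exceeds $1$. Hence a counterexample has $\log L\le B^{O(\log(1/\alpha))}=\exp(\log^{O(1)}(1/\alpha))$. ∎

## 5. Dimension-free recurrence on nilmanifolds

Given a nilmanifold $G/\Gamma$ of degree $s$, let $\mathcal P$ be the Lie algebra of adapted maps $\xi(x)=\sum_{j=0}^sx^j\xi_j$ from $\mathbb R$ to $\mathfrak g$.

Call a rational subalgebra $\mathcal E\subset\mathcal P$ *admissible* if, whenever $\xi\in\mathcal E$, it contains all real translates $\xi(\cdot+t)$ and the constant map $\xi(0)$. For example, $\mathcal P$ is admissible.

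Let $\mathfrak d\subset\mathfrak g$ be the subalgebra of constants in $\mathcal E$, and let $\mathcal E_0=\{\xi\in\mathcal E:\xi(0)=0\}$. Then $\mathcal E=\mathfrak d\oplus\mathcal E_0$. All values of members of $\mathcal E$ lie in $\mathfrak d$, and hence so do all their coefficients. Put
$$\xi^P(x,y)=\big(\xi(x+P_1(y)),\dots,\xi(x+P_k(y))\big)\in\mathfrak g^k.$$
Let $\mathfrak v$ be the span of all $\xi^P(x,y)$ with $\xi\in\mathcal E$ and $x,y\in\mathbb R$. Let $\mathfrak h=\mathfrak h(\mathcal E)$ be the Lie algebra generated by $\mathfrak v$.

The algebra $\mathfrak h$ is spanned by brackets of length at most $s$ in the coefficients of $\xi^P$, as $\xi$ runs over a basis of $\mathcal E$. So it is rational. It has height $K^*$ if $G/\Gamma$ is a $(D,K)$-nilmanifold and $\mathcal E$ has height at most $K$.

**Proposition 8.** *For $0<\alpha\le1/10$ there is $\eta(\alpha)\in(0,\alpha]$, with $1/\eta(\alpha)\le\exp\exp(\log^{O(1)}(1/\alpha))$, such that the following holds. Let $G/\Gamma$ be any nilmanifold of degree $s$, let $\mathcal E$ be admissible, and let $F:G/\Gamma\to[0,1]$ be continuous. Then*
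$$\int F(z_1)\,d\mu_{\mathfrak h}(z)\ge\alpha\quad\Longrightarrow\quad\int F(z_1)\cdots F(z_k)\,d\mu_{\mathfrak h}(z)\ge\eta(\alpha).$$

*Proof.* *Step 1: the linear pattern.* Let $v(x)=(x,x^2,\dots,x^s)$ and
$$W=\operatorname{span}_{\mathbb Q}\big\{(v(x+P_i(y)))_{i=1}^k:x,y\in\mathbb Z\big\}\subset(\mathbb Q^s)^k.$$
A linear form on $(\mathbb Q^s)^k$ corresponds to a tuple $(p_i)$ of polynomials of degree at most $s$ with $p_i(0)=0$. It annihilates $W$ exactly when
$$\sum_ip_i(x+P_i(y))=0\quad\text{identically.}\tag{5}$$
Setting $y=y_*$ in (5) gives $\sum_ip_i=0$. Thus $W$ contains the diagonal.

Suppose that (5) holds and that all entries other than $p_i,p_j$ vanish. Then $p_i(x)+p_j(x+P_j(y)-P_i(y))=0$. Since $P_j-P_i$ is nonconstant, this forces $p_i=p_j=0$. Thus every pair projection of $W$ is onto.

Let $w=\dim W$ and $m=sw$. Write points of $\mathbb Q^m$ as $u=(u^1,\dots,u^w)$ with $u^a\in\mathbb Q^s$. Define
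$$U=\{(u_1,\dots,u_k)\in(\mathbb Q^m)^k:\ (u_1^a,\dots,u_k^a)\in W\text{ for }1\le a\le w\}.$$
Call a point of $U$ *nondegenerate* if these $w$ vectors form a basis of $W$. This is the nonvanishing of a determinant $\Delta$. The pair $U,\Delta$ satisfies the hypotheses of Proposition 6 and does not depend on the nilmanifold.

*Step 2: mapping the pattern into the nilmanifold.* For $\xi\in\mathcal E$ and $t\in\mathbb R^s$ put $\xi[t]=\xi_0+\sum_{j=1}^st_j\xi_j$, so that $\xi[v(x)]=\xi(x)$. For $\boldsymbol\xi=(\xi^1,\dots,\xi^w)\in\mathcal E^w$ put
$$\Xi(u)=\sum_{a=1}^w\xi^a[u^a]\in\mathfrak d\qquad(u\in\mathbb Z^m).$$
We need two facts.

1. For every $u$, the linear map $\boldsymbol\xi\mapsto\Xi(u)$ has image $\mathfrak d$.
2. For every nondegenerate integer point $(u_1,\dots,u_k)\in U$, the linear map $\boldsymbol\xi\mapsto(\Xi(u_1),\dots,\Xi(u_k))$ has image $\mathfrak v$.

The first holds because $\mathcal E$ contains $\mathfrak d$. For the second, note that $b(\xi,(t_i)_i)=(\xi[t_i])_i$ is bilinear on $\mathcal E_0\times(W\otimes\mathbb R)$. By the definition of $W$,
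$$\mathfrak v=\operatorname{diag}(\mathfrak d)+\operatorname{span}b(\mathcal E_0,W).$$
The image in question is $\operatorname{diag}(\mathfrak d)+\sum_ab(\mathcal E_0,(u_i^a)_i)$. The two spaces agree because the vectors $(u_i^a)_i$ form a basis of $W$.

A nonzero character of $\mathfrak h$ cannot vanish on the generating subspace $\mathfrak v$. There are only countably many characters and integer points. So Theorem C shows that Lebesgue-almost every $\boldsymbol\xi\in\mathcal E^w$ has both of the following properties.

* For every $u\in\mathbb Z^m$, the sequence $e^{n\Xi(u)}\Gamma$ is equidistributed for $\mu_{\mathfrak d}$.
* For every nondegenerate integer point of $U$, the sequence $(e^{n\Xi(u_i)}\Gamma)_{i=1}^k$ is equidistributed for $\mu_{\mathfrak h}$.

Fix such a $\boldsymbol\xi$. Comparing the two properties shows that $\mu_{\mathfrak d}$ is the first marginal of $\mu_{\mathfrak h}$. Thus $\int F\,d\mu_{\mathfrak d}\ge\alpha$.

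*Step 3: Varnavides-type averaging.* Let $L\le\exp\exp(\log^{O(1)}(1/\alpha))$ be large enough for Proposition 6 at density $\alpha/4$. Put
$$S_n=\{u\in[L]^m:F(e^{n\Xi(u)}\Gamma)\ge\alpha/4\}.$$
The mean over $n$ of $\mathbb E_{u\in[L]^m}F(e^{n\Xi(u)}\Gamma)$ is at least $\alpha$. Hence $S_n$ has density at least $\alpha/4$ for a set of $n$ of lower density at least $\alpha/2$. For these $n$, Proposition 6 gives
$$\sum_{\substack{(u_1,\dots,u_k)\in U_L\\ \text{nondegenerate}}}\ \prod_{i=1}^kF(e^{n\Xi(u_i)}\Gamma)\ge(\alpha/4)^k.$$
There are at most $L^{mk}$ summands. Each has mean $\int\prod_iF(z_i)\,d\mu_{\mathfrak h}$ over $n$. So we may take $\eta(\alpha)=(\alpha/4)^{k+1}L^{-mk}$. ∎

## 6. The maximal translate increment

Fix $0<\alpha\le1/10$ and a set $A\subset\mathbb Z$ with no nontrivial progression. Put $f=1_A$ and $\eta=\eta(\alpha^2/8)$.

A *state* consists of:

* an arithmetic progression $I=x_0+q[L]$, whose length $L$ is the *length* of the state;
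* a nilmanifold $G/\Gamma$ and a function $F:G/\Gamma\to[0,1]$;
* an admissible algebra $\mathcal E$ and an element $\xi\in\mathcal E$.

It is a *$(D,K)$-state* if $G/\Gamma$ is a $(D,K)$-nilmanifold and if $q$, $\|F\|_{\rm Lip}$ and the height of $\mathcal E$ are at most $K$. Write $\varphi(x)=F(e^{\xi(x)}\Gamma)$. The *energy* of the state is
$$\mathbb E_I\big(f-(f-\varphi)^2\big)=\mathbb E_I(2f\varphi-\varphi^2).$$
The energy is at most $1$, and also at most $2\,\mathbb E_I\varphi$.

**Proposition 9.** *There is $\kappa\in(0,\eta/8]$, with $1/\kappa\le\exp(\log^{O(1)}(1/\eta))$, such that the following holds. Consider a $(D,K)$-state with $D,K\ge1/\kappa$, energy at least $\alpha^2/2$, and length $L\ge K^{\exp(D^C)}$. Then there is a $(2D,K^+)$-state of length at least $L^c$ for which one of the following holds.*

**(a)** *The energy has risen by at least $\kappa$, and $\dim G$ has risen by at most $1/\kappa$.*

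**(b)** *The nilmanifold is unchanged, $\dim\mathcal E$ has fallen, and the energy has fallen by at most $L^{-c}$.*

*Proof.* Translating $A$ and $\xi$, we may assume that $x_0=0$. Choose $0\le y_0<q$ with $q\mid P_i(y_0)$ for all $i$. Then
$$R_i(b)=P_i(y_0+qb)/q$$
has integer coefficients of size $K^{O(1)}$. Put
$$\ell=sd+1,\qquad M=\lfloor L^{1/(\ell+1/(2s))}\rfloor,\qquad\text{so that}\quad L\asymp M^{\ell+1/(2s)}.$$
Taking $C$ large ensures that $M$ exceeds any fixed power of the quantities $K^+$ that arise below. Define
$$\Lambda(f_1,\dots,f_k)=\mathbb E_{a\in[L]}\mathbb E_{b\in[M]}\prod_if_i\big(q(a+R_i(b))\big).$$
With $\mathfrak h=\mathfrak h(\mathcal E)$, consider the two estimates
$$\Big|\Lambda(\varphi,1,\dots,1)-\int F(z_1)\,d\mu_{\mathfrak h}\Big|\le\frac\eta4,\qquad\Big|\Lambda(\varphi,\dots,\varphi)-\int\prod_iF(z_i)\,d\mu_{\mathfrak h}\Big|\le\frac\eta4.\tag{6}$$

### Case 1: both estimates in (6) hold

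Since $P_1=0$, we have $\Lambda(\varphi,1,\dots,1)=\mathbb E_I\varphi\ge\alpha^2/4$. Thus $\int F(z_1)\,d\mu_{\mathfrak h}\ge\alpha^2/8$. Proposition 8 and (6) give
$$\Lambda(\varphi,\dots,\varphi)\ge3\eta/4.$$
On the other hand $\Lambda(f,\dots,f)=O(1/M)$, because only $O(1)$ values of $b$ give a progression with repeated entries.

Restricting all functions to $I$ changes these averages by $O(K^{O(1)}M^d/L)$, which is negligible. After telescoping, Lemma 5 applies with $\delta=\eta/(2k)$ and with $(f-\varphi)(q\,\cdot)1_{[L]}$ in one position. It gives $Q\le K^{O(1)}$ and $L'\asymp M^{1/2}$. On a proportion at least $\delta^{O(1)}$ of the translates
$$I_t=q(t+Q[L'])\subset I,$$
the function $f-\varphi$ has $U^{s+1}$-norm at least $\delta^{O(1)}$.

On each such translate, Theorem A supplies a $(B,B)$-nilsequence having correlation at least $1/B$ with $f-\varphi$. Here $B=\exp(\log^{O(1)}(1/\eta))$. This is a nilsequence in the variable $n$, where $x=q(t+Qn)$. Since adapted maps are preserved by real affine substitutions, it is also a $(B,B)$-nilsequence in $x$. Lemma 4 now gives a $[0,1]$-valued nilsequence on the product nilmanifold, whose energy on $I_t$ exceeds that of $\varphi$ by at least $B^{-2}$.

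On the other translates keep $\varphi$. By Lemma 3, the largest resulting energy exceeds the original energy by at least
$$\delta^{O(1)}B^{-2}-O(QL'/L)\ge\kappa,$$
for a suitable $\kappa\le\min(\eta/8,1/B)$ of the stated size. Note that $\kappa$ depends on neither $D$ nor $K$. Pass to the maximising translate and take the full algebra $\mathcal P$ as the new admissible algebra. This is outcome (a).

### Case 2: one of the estimates in (6) fails

*An obstruction valid on every translate.* Let $\widetilde F$ be the corresponding function $F(z_1)$ or $\prod_iF(z_i)$ on $G^k/\Gamma^k$. The average in (6) is
$$\mathbb E_{a\in[L]}\mathbb E_{b\in[M]}\widetilde F\big(e^{\xi^P(qa,\,y_0+qb)}\Gamma^k\big).$$
Replacing $a$ by $a+b^\ell$ changes it by $O(M^{-1/(2s)})$. So for some $a_1\in[L]$,
$$\Big|\mathbb E_{b\in[M]}\widetilde F\big(e^{\xi^P(q(a_1+b^\ell),\,y_0+qb)}\Gamma^k\big)-\int\widetilde F\,d\mu_{\mathfrak h}\Big|\ge\frac\eta8.$$
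Let $\chi$ be the nonzero character of $\mathfrak h$ given by Theorem B. Define the linear map
$$\Phi:\mathcal E\to\mathbb R[x,y],\qquad\Phi\zeta=\chi\circ\zeta^P,$$
and write
$$(\Phi\xi)(q(a_1+a),y_0+qb)=\sum_{i\le s,\ j<\ell}c_{ij}a^ib^j.$$
The exponents $\ell i+j$ are distinct. Substituting $a=b^\ell$, Theorem B therefore gives $\|c_{ij}\|\le K^+M^{-\ell i-j}$ for $(i,j)\ne(0,0)$.

Let $t$ be any integer with $|t|\le L$. The coefficient of $a^ib^j$ in $(\Phi\xi)(q(t+a),y_0+qb)$ is $\sum_{i'\ge i}\binom{i'}i(t-a_1)^{i'-i}c_{i'j}$. For $(i,j)\ne(0,0)$, its distance from $\mathbb Z$ is at most
$$K^+\sum_{i\le i'\le s}L^{i'-i}M^{-\ell i'-j}\le K^+M^{1/2-\ell i-j}\le K^+M^{-1/2}.\tag{7}$$

*The smaller algebra.* The map $\Phi$ vanishes on $[\mathcal E,\mathcal E]$ and commutes with translation in $x$. It is nonzero because $\mathfrak v$ generates $\mathfrak h$. Extending $\chi$ complex-linearly and evaluating at the common root gives
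$$\Phi(\zeta(0))=(\Phi\zeta)(0,y_*)\qquad(\zeta\in\mathcal E).\tag{8}$$
Hence $\mathcal E'=\ker\Phi$ is a proper admissible subalgebra of $\mathcal E$, of height $K^+$.

*A modulus independent of the translate.* Let $\Psi\zeta$ be the vector of nonconstant coefficients of $(\Phi\zeta)(qa,y_0+qb)$, viewed as a polynomial in $a,b$. Then $\Psi$ is a rational linear map of height $K^+$. It vanishes on $\mathfrak d$, so $\Psi\mathcal E=\Psi\mathcal E_0$. Choose a rational linear map $\Theta$ of height $K^+$, from the space of coefficient vectors to $\mathcal E_0$, such that $\Psi\Theta\Psi=\Psi$.

Let $Q\le K^+$ be the product of $r_0$ from (N2) and a common denominator for the entries of $\Theta$. Members of $\mathcal E_0$ have no constant term, so
$$e^{(\Theta z)(x)}\in\Gamma\quad\text{for every integer vector }z\text{ and every }x\in Q\mathbb Z.\tag{9}$$
Put $L'=\lfloor M^{1/(4s)}\rfloor$. Now choose the translate $I'=q(t+Q[L'])\subset I$ on which $\varphi$ has the largest energy. By Lemma 3, the loss in energy is at most $O(QL'/L)$.

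*Factorisation on this translate.* Let $\xi_t(x)=\xi(qt+x)$, which lies in $\mathcal E$. By (7), $\Psi\xi_t=z+\varepsilon$ with $z$ an integer vector and $|\varepsilon|\le K^+M^{-1/2}$. Put $\sigma=\Theta\varepsilon$ and $\rho=\Theta z$. Define $\xi''\in\mathcal E$ by
$$e^{\xi''}=e^{-\sigma}e^{\xi_t}e^{-\rho}.$$
By the Baker–Campbell–Hausdorff formula, $\xi''\equiv\xi_t-\sigma-\rho$ modulo $[\mathcal E,\mathcal E]$. Hence
$$\Psi\xi''=\Psi\xi_t-\Psi\Theta\Psi\xi_t=0.$$
So $\Phi\xi''$ is a constant. By (8), this constant lies in $\Phi(\mathfrak d)$.

If the constant is zero, put $X=0$. Otherwise choose $X\in\mathfrak d\cap r_0\mathbb Z^{\dim G}$ with $|X|\le K^+$ and $\Phi X\ne0$. A multiple of a suitable basis vector of $\mathfrak d$ will do. In both cases we can write $\Phi\xi''=(n+\theta)\Phi X$ with $n\in\mathbb Z$ and $0\le\theta<1$. Define $\xi'$ by
$$e^{\xi'}=e^{-\theta X}e^{\xi''}e^{-nX}.$$
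Then $\Phi\xi'=0$, so $\xi'\in\mathcal E'$. By (9) and (N2),
$$e^{\xi(qt+x)}\Gamma=e^{\sigma(x)}e^{\theta X}e^{\xi'(x)}\Gamma\qquad(x\in qQ[L']).$$
On this range, $|\sigma(x)|\le K^+M^{-1/2}(qQL')^s\le K^+M^{-1/4}$.

Take the new state to consist of $I'$, the same nilmanifold, the function $F'=F(e^{\theta X}\,\cdot)$, the algebra $\mathcal E'$ and its element $\xi'(\cdot-qt)$. By (N3), $\|F'\|_{\rm Lip}\le K^+$, and the new nilsequence differs from $\varphi$ by at most $K^+M^{-1/4}$ on $I'$. The total loss in energy is at most $K^+M^{-1/4}\le L^{-c}$. This is outcome (b). ∎

## 7. Proof of Theorem 1

Suppose that $A\subset[N]$ has density at least $\alpha$ and contains no nontrivial progression. Take $\kappa$ from Proposition 9 and put
$$D=\lceil\kappa^{-2}\rceil,\qquad J=(\lceil1/\kappa\rceil+1)\big((s+1)D+1\big).$$
Start from the state with $I=[N]$, $G/\Gamma=\mathbb R/\mathbb Z$, $F\equiv\alpha$, $\mathcal E=\mathcal P$ and $\xi=0$. It is a $(D,\lceil1/\kappa\rceil)$-state of energy at least $\alpha^2$.

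Suppose that $\log\log N\ge\kappa^{-C'}$ for a sufficiently large constant $C'$. We claim that Proposition 9 can be applied $J$ times in succession. By induction, during these applications the parameters satisfy
$$\log K\le\exp(JD^{O(1)})\le\exp(\kappa^{-O(1)}),\qquad\log L\ge c^J\log N.$$
So the length hypothesis always holds, and the steps of type (b) lose at most $\alpha^2/2$ in total. The energy therefore stays at least $\alpha^2/2$. Since it never exceeds $1$, at most $1/\kappa$ steps have type (a). Consequently $\dim G\le1+\kappa^{-2}\le2D$ throughout, and we may use the dimension parameter $2D$ at every step. This proves the claim.

A run of consecutive steps of type (b) has length at most $\dim\mathcal P\le(s+1)\dim G$. After $i$ steps of type (a), this is at most $(s+1)(1+i/\kappa)$. The total number of steps is therefore at most
$$\frac1\kappa+\sum_{0\le i\le1/\kappa}(s+1)\Big(1+\frac i\kappa\Big)\le\frac1\kappa+(s+1)\Big(\frac1\kappa+1\Big)\Big(1+\frac1{2\kappa^2}\Big)<J.$$
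This is a contradiction.

Hence $\log\log N<\kappa^{-C'}$. By Propositions 8 and 9,
$$\kappa^{-C'}\le\exp\big(\log^{O(1)}(1/\eta)\big)\le\exp\exp\big(\log^{O(1)}(1/\alpha)\big).$$
Thus $N<\exp\exp\exp\exp(\log^C(1/\alpha))$ for a suitable $C$, which proves Theorem 1. ∎
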